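\documentclass[a4paper,12pt,oneside,reqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\BB}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\DD}{\mathcal D}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\II}{\mathcal I}
\newcommand{\LL}{\mathcal L}
\newcommand{\MM}{\mathcal M}
\newcommand{\Sol}{\mathcal S}
\newcommand{\VV}{\mathcal V}
\newcommand{\ve}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\tg}{\mathsf t}
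\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sech}{sech}

\begin{document}

\title[Critical exponents of the $p$-spin dynamics]
{Critical exponents at the dynamic phase transition of the $p$-spin model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the critical behavior of the Glauber dynamics of the Ising $p$-spin model, for every $p\geq3$, at the temperature where its high temperature stationary phase ends. The overlap correlation function relaxes in two steps, governed by two explicit exponents $a$ and $b$ and joined by a universal scaling function, and the relaxation time diverges with exponent $\frac1{2a}+\frac1{2b}$. These are the laws predicted by the mode-coupling theory of the glass transition. They are obtained from a second order expansion of a cavity variational problem and from a comparison principle for the limiting scaling equation.
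\end{abstract}

\maketitle

\section{Introduction.}\label{S1}

The dynamic phase diagram of a mean-field spin glass contains a high temperature phase, in which the dynamics forgets its past, and a glassy phase, in which it ages. For the Random Hopping Dynamics of the Random Energy Model (REM), Gayrard and Hartung \cite{GH} described the whole diagram, including the correlation function on the critical line between the two phases. On the aging side, the REM picture has been extended to Metropolis dynamics \cite{CW}, \cite{Ga}, and to the Random Hopping Dynamics of $p$-spin models \cite{BBC}, \cite{BG}. All these processes are simplified versions of the Glauber dynamics of the $p$-spin model. In this paper we determine how the high temperature phase of that dynamics ends.

Since the work of Kirkpatrick and Thirumalai \cite{KT}, the answer is expected to be given by the \emph{mode-coupling theory} of supercooled liquids (see \cite{BGS}, \cite{Le}, \cite{Go85} and the book \cite{Go09}). This is a main reason why the $p$-spin model serves as the mean-field model of the glass transition. As the inverse temperature $\beta$ increases to a critical value $\beta_d$, the correlation function should approach a plateau like $t^{-a}$, leave it like $-t^{b}$, and decay on a time-scale $(\beta_d-\beta)^{-\gamma}$, where
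\begin{equation}\label{exponents}
\frac{\Gamma(1-a)^2}{\Gamma(1-2a)}=\frac{\Gamma(1+b)^2}{\Gamma(1+2b)}=\lambda,
\qquad
\gamma=\frac1{2a}+\frac1{2b},
\end{equation}
for a model dependent number $\lambda$. For the spherical model these laws were read off from a closed integro-differential equation \cite{CHS}. No such equation is available for Ising spins, and the value of $\lambda$ was only predicted in 2012, by a replica computation \cite{CFL}, \cite{FLPR}. We prove these predictions for every $p\ge3$.

Rigorous results on the Glauber dynamics of the Ising $p$-spin model have so far stayed away from the critical point. Fast mixing is known for $\beta$ of order $(p^3\log p)^{-1/2}$ \cite{ABXY}, \cite{AJKPV}. For large $p$, mixing from the worst initial state is slow when $\beta\geq K\log p/p$ \cite{KW}, and the Gibbs measure shatters above $(1+o_p(1))\beta_d$ \cite{EA}. For spherical models the limiting equations are established and have been studied in \cite{BDG}, \cite{DGM}, \cite{DS}. Existence, complete monotonicity and long time limits of solutions of mode-coupling equations are due to G\"otze and Sj\"ogren \cite{GS}. To our knowledge, the laws \eqref{exponents} have only been derived through formal expansions, even for these closed equations. The case $p=2$ has a continuous transition, with no plateau, and is a different problem (see \cite{SZ}, \cite{Sz}, \cite{OA}).

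\subsection{The setting.}\label{S1.1}
Fix an integer $p\geq 3$. For $x\in\VV_n=\{-1,1\}^n$ and $S\subset\{1,\dots,n\}$ write $x_S=\prod_{i\in S}x_i$. The Hamiltonian is
\begin{equation}\label{H}
\HH_n(x)=-\sqrt{n\big/\tbinom np}\,\sum_{|S|=p}J_S\,x_S ,
\end{equation}
where the $J_S$ are independent standard Gaussian variables with joint law $\P$. The Gibbs measure is $\mu_n(x)=Z_n^{-1}e^{-\beta\HH_n(x)}$. In the (heat-bath) \emph{Glauber dynamics} $(X_n(t),t\geq0)$ each spin is resampled at rate one from $\mu_n$, conditionally on the other spins. We start it in $\mu_n$. Writing $R(x,y)=n^{-1}\sum_ix_iy_i$, the \emph{overlap correlation function} is
\begin{equation}\label{Cn}
\CC_n(t)=E_{\mu_n}\bigl[R(X_n(0),X_n(t))\bigr],
\end{equation}
where the expectation is taken for fixed couplings $J$.

Throughout, $Z$ is a standard Gaussian variable. For $m\geq0$ and $0\le q\le 1$ set
\begin{equation}\label{psi}
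\psi(m)=E\tanh(m+\sqrt m Z),\qquad m_\beta(q)=p\beta^2q^{p-1},\qquad \Delta_\beta(q)=q-\psi(m_\beta(q)).
\end{equation}
The \emph{dynamic} critical point is
\[
\beta_d=\inf\{\beta>0:\ \Delta_\beta(q)=0\text{ for some }q\in(0,1]\}.
\]
The \emph{static} critical point $\beta_c$ is the largest $\beta$ for which $n^{-1}\log(Z_n/\E Z_n)\to0$ in $\P$-probability. By a theorem of Chen \cite{Ch}, this convergence holds if and only if $\int_0^rq^{p-2}\Delta_\beta(q)\,dq\geq0$ for all $r\in(0,1]$. (Allowing repeated indices in \eqref{H}, as is done there, does not change the limiting free energy.) In particular $\beta_d\le\beta_c$.

\begin{lemma}\label{L:fixed}
The function $\Delta_{\beta_d}$ has exactly one zero $q_d$ in $(0,1]$. Set $m_d=m_{\beta_d}(q_d)$, $w_k=E\sech^{2k}(m_d+\sqrt{m_d}Z)$, and
\begin{equation}\label{lambda}
\lambda=\frac{1}{w_3}\Bigl(2(w_2-w_3)+\frac{(p-2)\,w_2^2}{2q_d}\Bigr).
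\end{equation}
Then $0<\lambda<1$.
\end{lemma}

The function $\Lambda(x)=\Gamma(1-x)^2/\Gamma(1-2x)$ increases strictly from $0$ to $1$ on $(-\infty,0]$ and decreases strictly from $1$ to $0$ on $[0,\frac12)$. Hence \eqref{exponents} and \eqref{lambda} define $a\in(0,\frac12)$, $b>0$ and $\gamma$ uniquely. We measure the distance to the critical point by
\begin{equation}\label{eps}
\ve=\ve(\beta)=\kappa\,(\beta_d-\beta),\qquad \kappa=\frac{2q_d\,w_2^2}{(p-1)\beta_d\,w_3}.
\end{equation}

\subsection{Main results.}\label{S1.2}
A preliminary theorem identifies the object to be studied and shows that $\beta_d$ is where the stationary phase ends.

\begin{theorem}[Infinite volume limit]\label{T:limit}
For $0<\beta\le\beta_c$ there is a deterministic, completely monotone function $\CC_\beta$ such that $\CC_n(t)\to\CC_\beta(t)$ in $\P$-probability for all $t\ge0$. Its limit at infinity is $0$ if $\beta<\beta_d$, is $q_d$ if $\beta=\beta_d$, and is at least $q_d$ if $\beta>\beta_d$.
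\end{theorem}

The next three theorems are the main results of the paper. We begin with the critical point itself.

\begin{theorem}[Critical decay]\label{T:crit}
The function $\CC_{\beta_d}-q_d$ is regularly varying at infinity with index $-a$. In particular, as $t\to\infty$,
\[
\CC_{\beta_d}(t)-q_d=t^{-a+o(1)}.
\]
\end{theorem}

For $\beta<\beta_d$ and $0<q<1$ let $\tau_\beta(q)$ be the unique time at which $\CC_\beta$ equals $q$. By Theorem \ref{T:limit}, it is the limit in probability of the time at which $\CC_n$ reaches $q$. We call $t_\beta=\tau_\beta(q_d)$ the \emph{plateau time} and $\tau_\beta=\tau_\beta(q_d/2)$ the \emph{relaxation time}.

\begin{theorem}[Divergence of the two time-scales]\label{T:times}
As $\beta\uparrow\beta_d$,
\begin{equation}\label{times}
t_\beta=(\beta_d-\beta)^{-\frac1{2a}+o(1)},\qquad
\tau_\beta=(\beta_d-\beta)^{-\frac1{2a}-\frac1{2b}+o(1)} .
\end{equation}
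Moreover, for every $q\in(0,q_d)$ the ratio $\tau_\beta(q)/\tau_\beta$ stays bounded away from $0$ and $\infty$.
\end{theorem}

\begin{theorem}[Two-step relaxation]\label{T:twostep}
The following holds as $\beta\uparrow\beta_d$, for every $u>0$.

\noindent{\rm(i) (Plateau.)} There is a function $G_\lambda$, which depends on the model only through $\lambda$, such that
\[
\ve^{-1/2}\bigl(\CC_\beta(ut_\beta)-q_d\bigr)\to G_\lambda(u).
\]
{\rm(ii) (Approach to the plateau.)} If $t=t(\beta)\to\infty$ and $t/t_\beta\to0$, then
\[
\CC_\beta(t)-q_d=t^{-a+o(1)}\qquad\text{and}\qquad\frac{\CC_\beta(ut)-q_d}{\CC_\beta(t)-q_d}\to u^{-a}.
\]
{\rm(iii) (Von Schweidler law.)} If $t/t_\beta\to\infty$ and $t/\tau_\beta\to0$, then
\[
q_d-\CC_\beta(t)=(t/\tau_\beta)^{b+o(1)}\qquad\text{and}\qquad\frac{q_d-\CC_\beta(ut)}{q_d-\CC_\beta(t)}\to u^{b}.
\]
\end{theorem}

\begin{remark}
For $p=3$ a numerical evaluation gives $q_d\approx0.643$, $\lambda\approx0.743$, $a\approx0.31$, $b\approx0.57$ and $\gamma\approx2.5$. These values are not used in the proofs.
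\end{remark}

\begin{remark}
The results concern the equilibrium dynamics, with $n\to\infty$ taken first. We do not determine the prefactors hidden in the $o(1)$ of the exponents, and we do not prove that $\CC_\beta(u\tau_\beta)$ has a unique limit. The aging dynamics at $\beta>\beta_d$ is not studied here.
\end{remark}

\subsection{The scaling equation.}\label{S1.3}
In the theory of aging, correlation functions are governed by a limiting clock process. Here that role is played by a limiting equation. For a function $f$ on $(0,\infty)$ and $z>0$ write
\[
\wh f(z)=\int_0^\infty ze^{-zt}f(t)\,dt,\qquad \Var_z(f)=\wh{f^2}(z)-\wh f(z)^2 .
\]
These are the mean and the variance of $f(T)$ for an exponential time $T$ of rate $z$.

\begin{definition}
For $\epsilon\geq0$, let $\Sol_\epsilon$ be the set of non-constant functions $G$ on $(0,\infty)$ such that $-G'$ is completely monotone, $G^2$ is integrable at $0$, and
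\begin{equation}\label{scaling}
\lambda\,\wh{G^2}(z)=\wh G(z)^2+\epsilon\qquad\text{for all }z>0.
\end{equation}
\end{definition}

Such a function is analytic, convex and strictly decreasing, so that $|G|$ grows at most linearly. Equation \eqref{scaling} is G\"otze's scaling equation \cite{Go85}. Inserting a power of $t$ in it, with $\epsilon=0$, gives \eqref{exponents}. What we need is that there are no other solutions.

\begin{theorem}[Classification of solutions]\label{T:class}
Let $0<\lambda<1$.

\noindent{\rm(i)} Every element of $\Sol_0$ is of the form $ct^{-a}$ or $-ct^{b}$ with $c>0$.

\noindent{\rm(ii)} There is at most one $G\in\Sol_1$ with $G(1)=0$. It satisfies $G(0+)=\infty$ and $G(\infty)=-\infty$.
\end{theorem}

The function $G_\lambda$ of Theorem \ref{T:twostep} is the solution in (ii). Its existence will follow from the proof.

The plan of the paper is the following. Section \ref{S2} states three conditions on a family of correlation functions which imply the main results. Theorem \ref{T:class} is proved in Section \ref{S3}, and the sufficiency of the conditions in Section \ref{S4}. Section \ref{S5} contains estimates on the Glauber dynamics. They are used in Section \ref{S6} to reduce it to a single spin in a Gaussian bath, whose correlation function is expanded in Section \ref{S7}. The conditions are verified in Section \ref{S8}. Lemma \ref{L:fixed} is proved in Appendix \ref{A}. The letter $K$ denotes constants whose value may change from line to line.

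\section{Key tools and strategy.}\label{S2}

In this section and in Section \ref{S4} we forget about the spin system. We are given numbers $0<\beta_0<\beta_d$, $q_d,\lambda\in(0,1)$ and $\kappa,K_0>0$, and we set $\ve(\beta)=\kappa(\beta_d-\beta)$. We are also given a continuous function $\Delta_\beta(q)$ on $[\beta_0,\beta_d]\times[0,1]$, and completely monotone functions $C_\beta$, $\beta_0\le\beta\le\beta_d$, with $C_\beta(0)=1$ and $|C_\beta'|\le1$. Set $G_\beta=C_\beta-q_d$.

\smallskip
\noindent{\bf Condition (A0).} For $q>0$ we have $\Delta_\beta(q)>0$, except at $(\beta,q)=(\beta_d,q_d)$. As $(\beta,g)\to(\beta_d,0)$,
\begin{equation}\label{A0}
\Delta_\beta(q_d+g)=K_0\bigl((1-\lambda)g^2+\ve(\beta)\bigr)(1+o(1)).
\end{equation}

\noindent{\bf Condition (A1).} There is $K<\infty$ such that, for all $\beta$ and all $z>0$,
\begin{align}
\Delta_\beta(\wh C_\beta(z))&\le K\bigl(\Var_z(C_\beta)+z\bigr),\label{A1a}\\
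\Var_z(C_\beta)&\le K\Delta_\beta(\wh C_\beta(z))\qquad\text{if }\wh C_\beta(z)>q_d/2.\label{A1b}
\end{align}

\noindent{\bf Condition (A2).} Whenever $\beta_j\to\beta_d$, $\sigma_j\to0$, and
\begin{equation}\label{A2h}
z_j=o(\sigma_j^2),\qquad \wh{G_{\beta_j}^2}(z_j)=O(\sigma_j^2),\qquad \wh{|G_{\beta_j}|^3}(z_j)=o(\sigma_j^2),
\end{equation}
we have
\begin{equation}\label{A2}
\Delta_{\beta_j}(\wh C_{\beta_j}(z_j))=\lambda K_0\Var_{z_j}(C_{\beta_j})+o(\sigma_j^2).
\end{equation}

\begin{theorem}\label{T:abstract}
Assume Conditions {\rm(A0), (A1)} and {\rm(A2)}. Then $C_\beta(\infty)=0$ for $\beta<\beta_d$, $C_{\beta_d}(\infty)=q_d$, and the conclusions of Theorems \ref{T:crit}, \ref{T:times} and \ref{T:twostep} hold for the family $(C_\beta)$.
\end{theorem}

Condition (A1) says that the correlation function can only stay put, on a logarithmic time axis, near a zero of $\Delta_\beta$. It also gives compactness when we magnify a neighborhood of the plateau. Condition (A2) identifies the limits as solutions of \eqref{scaling}, and Theorem \ref{T:class} does the rest. Only real values of $z$ occur in the conditions. This is what allows us to verify them by variational methods, without a closed equation for $\CC_\beta$.

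\begin{remark}
Theorem \ref{T:abstract} also applies to the mode-coupling equation of the spherical $p$-spin model,
\[
C'(t)+C(t)+\int_0^tm_\beta(C(t-u))\,C'(u)\,du=0,\qquad C(0)=1,
\]
whose solution is completely monotone \cite{GS}. This equation reads $\wh C=\psi_0(\wh{m_\beta(C)}+z)$ with $\psi_0(m)=m/(1+m)$. Taking $\Delta_\beta(q)=q-\psi_0(m_\beta(q))$, the three conditions follow from Taylor's formula as in Section \ref{S8}, with $q_d=(p-2)/(p-1)$ and $\lambda=1/2$.
\end{remark}

\section{Properties of the scaling equation.}\label{S3}

In this section we prove Theorem \ref{T:class}. The proof rests on a compactness lemma and a comparison principle.

\begin{lemma}\label{L:compact}
Let $G_j$ be functions on $(0,\infty)$, square integrable at $0$, such that $-G_j'$ is completely monotone and $\wh G_j(1)$ is bounded. Suppose that there is $K$ such that, for each $z>0$ and all large enough $j$,
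\begin{equation}\label{rev}
\wh{G_j^2}(z)\le K\bigl(\wh G_j(z)^2+1\bigr).
\end{equation}
Then a subsequence converges locally uniformly, and in $L^2(e^{-zt}dt)$ for every $z>0$, to a function $G$ such that $-G'$ is completely monotone.
\end{lemma}

\begin{proof}
The $G_j$ are monotone and bounded in $L^2(e^{-t}dt)$, hence locally bounded. By convexity, $|G_j(t)|\le Kt$ for $t\geq1$. A subsequence therefore converges locally uniformly to some $G\in L^2(e^{-t}dt)$, with $-G'$ completely monotone, and $\wh G_j(z)\to\wh G(z)$ for all $z$. It remains to exclude a concentration of $G_j^2$ at the origin. By \eqref{rev},
\[
\limsup_j\int_0^{1/z}G_j^2\,dt\le \frac ez\limsup_j\wh{G_j^2}(z)\le \frac{eK}{z}\bigl(\wh G(z)^2+1\bigr).
\]
The right-hand side vanishes as $z\to\infty$, because $G$ is square integrable at $0$ and $\sqrt z\,e^{-zt}$ tends weakly to zero in $L^2(dt)$.
\end{proof}

We next write \eqref{scaling} in the time variable. Let $\MM$ be the set of strictly decreasing $C^1$ functions on $(0,\infty)$ that are square integrable at $0$ and grow at most polynomially. For $G\in\MM$ let $\rho(du)=|G'(u)|du$ and
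\begin{align*}
A_G(t)&=\rho\otimes\rho\,\{(u,u'):\max(u,u')\le t<u+u'\}\\
&=\bigl(G(t/2)-G(t)\bigr)^2+2\int_0^{t/2}\bigl(G(t-u)-G(t)\bigr)\rho(du).
\end{align*}
Since $\int_0^1u\,\rho(du)<\infty$, the function $A_G$ is finite and continuous. If $T$ is exponential with rate $z$, the covariance of the indicators of $\{T>u\}$ and $\{T>u'\}$ is $e^{-z\max(u,u')}-e^{-z(u+u')}$. Integrating against $\rho\otimes\rho$ gives $\Var_z(G)=\wh A_G(z)$. Consequently,
\begin{equation}\label{N}
N_G:=A_G-(1-\lambda)G^2\qquad\text{satisfies}\qquad\wh N_G=\lambda\wh{G^2}-\wh G^2,
\end{equation}
and \eqref{scaling} is equivalent to $N_G\equiv\epsilon$. The transform of $t^{-x}$ is $\Gamma(1-x)z^x$. Thus, if $G(t)=ct^{-x}$ belongs to $\MM$,
\begin{equation}\label{power}
N_G=(\lambda-\Lambda(x))\,G^2 .
\end{equation}

\begin{lemma}[Comparison]\label{L:comp}
Let $G_1,G_2\in\MM$ and $t>0$.

\noindent{\rm(i)} If $G_1\le G_2$ on $(0,t]$ and $G_1(t)=G_2(t)$, then $N_{G_1}(t)\le N_{G_2}(t)$. Equality holds only if $G_1=G_2$ on $(0,t]$.

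\noindent{\rm(ii)} If $G_1<G_2$ near $0$ and $N_{G_1}\geq N_{G_2}$ on $(0,t]$, then $G_1<G_2$ on $(0,t]$.
\end{lemma}

\begin{proof}
(i) Let $g=G_1(t)$. For $y>g$ let $T_i(y)\in[0,t)$ be the inverse of $G_i$, extended by $0$ for $y\geq G_i(0+)$. These functions are continuous and $T_1\le T_2$. By a change of variables, $A_{G_i}(t)$ is the area of
\[
\{(y,y')\in(g,\infty)^2:\ T_i(y)+T_i(y')>t\}.
\]
The first of these two regions is contained in the second. Suppose that $T_1(y)<T_2(y)$ for some $y$. As $T_1$ takes all values in $(0,t)$, there is $y'$ with $t-T_2(y)<T_1(y')<t-T_1(y)$. A neighborhood of $(y,y')$ then lies in the second region and not in the first, so the inequality is strict.

(ii) At a first point of contact, (i) would give $N_{G_1}<N_{G_2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:class}]
(i) The argument is a nonlinear version of the classical proof of the Choquet--Deny theorem \cite{CD}. If $G\in\Sol_0$ then $\wh G$ does not vanish, by \eqref{scaling}. It tends to $G(0+)$ as $z\to\infty$ and to $G(\infty)$ as $z\to0$. Hence $G$ is everywhere positive or everywhere negative. Fix one of the two signs and let $\Sol$ be the corresponding part of $\Sol_0$, which we may assume to be non-empty. It is invariant under $G\mapsto cG(c'\,\cdot)$ for $c,c'>0$. By Lemma \ref{L:compact}, the set $\{G\in\Sol:|\wh G(1)|=1\}$ is sequentially compact. So the ratio $G(2)/G(1)$ attains its maximum and its minimum on $\Sol$.

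Let $G$ realize one of these two extrema, and write its value as $2^{-x}$. By invariance, the two elements $G(2\,\cdot)$ and $2^{-x}G$ of $\Sol$ are ordered on $(0,\infty)$. They agree at $t=1$. By Lemma \ref{L:comp} (i) and analyticity they are equal, that is, $t^xG(t)$ is a periodic function of $\log t$. Since $G\in\MM$, we have $0<x<\frac12$ if $G$ is positive and $x<0$ if $G$ is negative. At a maximum of $t^xG(t)$, the function $G$ is touched from above by a power $ct^{-x}\in\MM$. At a minimum it is touched from below by such a power. Lemma \ref{L:comp} (i) and \eqref{power} give $\lambda-\Lambda(x)\geq0$ and $\lambda-\Lambda(x)\le0$ respectively. Hence $x=a$ or $x=-b$, according to the sign, and the case of equality in the lemma shows that $G$ is a power. In particular the maximum and the minimum of $G(2)/G(1)$ coincide. Every element of $\Sol$ is thus extremal, which proves (i).

(ii) Let $G\in\Sol_1$ with $G(1)=0$. By \eqref{scaling}, $\Var_z(G)\geq1$ for all $z$. Letting $z\to\infty$ and $z\to0$, we see that $G(0+)=\infty$ and $G(\infty)=-\infty$. By Lemma \ref{L:compact}, the functions $G(\delta\,\cdot)/\wh G(1/\delta)$ converge, along subsequences of any sequence $\delta\to0$, to positive elements of $\Sol_0$. By (i), $G$ is regularly varying at $0$ with index $-a$.

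Let $c>1>c'$. Then $c^aG(c\,\cdot)\in\Sol_{c^{2a}}$, $G(c'\,\cdot)\in\Sol_1$, and the first function is smaller than the second near $0$. By Lemma \ref{L:comp} (ii) it is smaller everywhere. Letting $c'\uparrow1$ we find that $t^aG(t)$ is non-increasing. It therefore has a limit $L(G)\in(0,\infty]$ at $0$.

To see that this limit is finite, consider $F(t)=Lt^{-a}-DL^{-1}t^a$ with $L,D>0$. By \eqref{N},
\[
N_F(t)=2D\bigl(\Gamma(1-a)\Gamma(1+a)-\lambda\bigr)+D^2L^{-2}(\lambda-\Lambda(-a))\,t^{2a}.
\]
Since $\Gamma(1-a)\Gamma(1+a)\geq1$, we can choose $D$ so that the first term equals $2$. We then choose $L$ so large that $N_F\geq1$ on $(0,1]$ and $F(1)>0$. If $L(G)$ were infinite, Lemma \ref{L:comp} (ii) would give $G(1)>F(1)>0$, a contradiction.

Finally, let $\widetilde G$ be a second solution, and choose $c$ so that $\widetilde G(ct)/G(t)\to1$ as $t\to0$. By Lemma \ref{L:comp} (ii), $G(t/c')<\widetilde G(ct)<G(c't)$ for all $t>0$ and $c'<1$. Hence $\widetilde G(c\,\cdot)=G$. As both functions vanish only at $1$, $c=1$.
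\end{proof}

\section{Proof of Theorem \ref{T:abstract}.}\label{S4}

We assume Conditions (A0), (A1) and (A2) throughout this section. We first describe what happens away from the plateau.

\begin{lemma}\label{L:away}
For $\beta<\beta_d$ we have $C_\beta(\infty)=0$. Moreover, let $\beta_j\to\beta_d$ (possibly with $\beta_j=\beta_d$).

\noindent{\rm(i)} Every locally uniform limit point $C_*$ of $C_{\beta_j}$ satisfies $C_*>q_d$, $C_*(\infty)=q_d$, and $\int_0^\infty(C_*-q_d)^2dt=\infty$.

\noindent{\rm(ii)} If $t_j\to\infty$, every pointwise limit point $f$ of $C_{\beta_j}(t_j\,\cdot)$ is completely monotone on $(0,\infty)$, and both $f(0+)$ and $f(\infty)$ belong to $\{0,q_d\}$.
\end{lemma}

\begin{proof}
Only (A0) and (A1) are used. Letting $z\to0$ in \eqref{A1a} gives $\Delta_\beta(C_\beta(\infty))\le0$, whence the first claim. In the situation of (ii), \eqref{A1a} yields $\Delta_{\beta_d}(\wh f(z))\le K\Var_z(f)$, and we let $z\to\infty$ and $z\to0$.

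For (i), note that $C_*$ is completely monotone and satisfies \eqref{A1a} and \eqref{A1b} with $\beta=\beta_d$. As before $C_*(\infty)\in\{0,q_d\}$. So $C_*$ is strictly decreasing and $\Var_z(C_*)>0$. By \eqref{A1b}, $\wh C_*$ never takes the value $q_d$. Since $\wh C_*(\infty)=1$, this forces $C_*(\infty)=q_d$. Set $G_*=C_*-q_d$. By \eqref{A1b} and \eqref{A0}, $\wh{G_*^2}(z)\le K\wh G_*(z)^2$ for small $z$. If $G_*$ were in $L^2(0,\infty)$, the right-hand side would be $o(z)$ as $z\to0$, whereas the left-hand side would be asymptotic to $z\int G_*^2$. This is impossible.
\end{proof}

\begin{proposition}\label{P:blowup}
Let $\beta_j\to\beta_d$ and let $t_j$ be such that $G_{\beta_j}(t_j)\to0$. Set $s_j^2=G_{\beta_j}(t_j)^2+\ve(\beta_j)$. Then, along a subsequence, $\ve(\beta_j)/s_j^2$ converges to some $\epsilon$, and $G_{\beta_j}(t_j\,\cdot)/s_j$ converges locally uniformly to an element of $\Sol_\epsilon$.
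\end{proposition}

\begin{proof}
Write $G_j=G_{\beta_j}(t_j\,\cdot)$ and $\ve_j=\ve(\beta_j)$. By Lemma \ref{L:away} (i), $t_j\to\infty$. A limit point $f$ as in Lemma \ref{L:away} (ii) is analytic and satisfies $f(0+)=f(1)=q_d$, so it is constant. Hence $G_j\to0$ pointwise and $\wh G_j(z)\to0$ for every $z$. By \eqref{A1b} and \eqref{A0}, applied at $z/t_j$, there is $K$ such that for each $z$ and all large $j$,
\begin{equation}\label{rev2}
\wh{G_j^2}(z)\le K\bigl(\wh G_j(z)^2+\ve_j\bigr).
\end{equation}
Let $\sigma_j^2=\wh G_j(1)^2+\ve_j$, which is positive and tends to zero. By Lemma \ref{L:compact} we may assume that $G_j/\sigma_j$ converges to some $G$, locally uniformly and in every $L^2(e^{-zt}dt)$, and that $\ve_j/\sigma_j^2\to\epsilon'$.

Fix $z>0$. We check \eqref{A2h} for $z_j=z/t_j$. The second relation is clear. The third holds because $G_j^2/\sigma_j^2$ is uniformly integrable for $e^{-zt}dt$, while $G_j$ is bounded and tends to zero. For the first, \eqref{rev2} gives
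\[
Kt_j\sigma_j^2\geq t_j\wh{G_j^2}(1)=\int_0^\infty e^{-t/t_j}G_{\beta_j}(t)^2dt ,
\]
and the integral diverges by Fatou's lemma and Lemma \ref{L:away} (i).

Dividing \eqref{A2} by $K_0\sigma_j^2$ and using \eqref{A0}, we obtain $(1-\lambda)\wh G(z)^2+\epsilon'=\lambda\Var_z(G)$. This is \eqref{scaling}. As $\wh G(1)^2+\epsilon'=1$, the function $G$ is not constant, and $G\in\Sol_{\epsilon'}$. Finally $s_j^2/\sigma_j^2\to G(1)^2+\epsilon'$, which is positive by Theorem \ref{T:class} (i). We may therefore normalize by $s_j$ instead of $\sigma_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:abstract}]
The values of $C_\beta(\infty)$ are given by Lemma \ref{L:away}. Proposition \ref{P:blowup} with $\beta_j=\beta_d$ and $t_j\to\infty$, together with Theorem \ref{T:class} (i), proves Theorem \ref{T:crit}. The same proposition with $t_j=t_{\beta_j}$, together with Theorem \ref{T:class} (ii), proves Theorem \ref{T:twostep} (i).

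Next let $0<q<q_d$ and $t_j=\tau_{\beta_j}(q)$. This sequence diverges by Lemma \ref{L:away} (i). A limit point $f$ of $C_{\beta_j}(t_j\,\cdot)$ has $f(1)=q$, hence $f(\infty)=0$. It follows that $\tau_\beta(q')/\tau_\beta(q)$ stays bounded for every $0<q'<q$. This is the last assertion of Theorem \ref{T:times}.

Fix a small $\eta>0$. Arguing by contradiction from Proposition \ref{P:blowup} and Theorem \ref{T:class} (i), we find a small $\delta>0$ with the following property. If $\beta\geq\beta_d-\delta$ and $\sqrt\ve/\delta\le|G_\beta(t)|\le\delta$, then $\log_2(G_\beta(2t)/G_\beta(t))$ is within $\eta$ of $-a$ when $G_\beta(t)>0$, and within $\eta$ of $b$ when $G_\beta(t)<0$.

For $\beta<\beta_d$ close to $\beta_d$, let $t_1<t_2<t_3<t_4$ be the times at which $G_\beta$ equals $\delta$, $\sqrt\ve/\delta$, $-\sqrt\ve/\delta$ and $-\delta$. With constants depending on $\delta$,
\[
t_1\asymp1,\qquad t_2\asymp t_3\asymp t_\beta,\qquad t_4\asymp\tau_\beta .
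\]
The first relation follows from Lemma \ref{L:away} (i), and the third was just proved. The second follows from Theorem \ref{T:twostep} (i), since $G_\lambda$ decreases from $\infty$ to $-\infty$. Summing over dyadic scales and using monotonicity, we get
\begin{align*}
\bigl|\log G_\beta(t)+a\log t\bigr|&\le\eta|\log t|+K_\delta, &&t_1\le t\le t_2,\\
\bigl|\log|G_\beta(t)|-b\log(t/\tau_\beta)\bigr|&\le\eta|\log(t/\tau_\beta)|+K_\delta, &&t_3\le t\le t_4 .
\end{align*}
Take $t=t_2$ and $t=t_3$. As $\eta$ is arbitrary, we obtain $t_\beta=\ve^{-1/(2a)+o(1)}$ and $\tau_\beta/t_\beta=\ve^{-1/(2b)+o(1)}$, which is \eqref{times}. The two displayed bounds also give the first statements of Theorem \ref{T:twostep} (ii) and (iii). In both regimes $G_\beta(t)\to0$ and $|G_\beta(t)|/\sqrt\ve\to\infty$. The ratio limits thus follow from Proposition \ref{P:blowup} and Theorem \ref{T:class} (i).
\end{proof}

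\section{The Glauber dynamics: some estimates.}\label{S5}

We return to the spin system. All constants are uniform for $\beta$ in a bounded set. Write $U=-\beta\HH_n=\theta\sum_SJ_Sx_S$, with $\theta^2=\beta^2n/\binom np$, and $v=\theta^2\binom{n-1}{p-1}=p\beta^2$. Let $x^i$ be the configuration $x$ with spin $i$ flipped, and set
\[
D_if(x)=f(x^i)-f(x),\qquad\partial_if=-\tfrac12x_iD_if,\qquad\nabla f=(\partial_if)_{i\le n}.
\]
The function $\partial_if$ does not depend on $x_i$. The generator of the dynamics is
\[
Lf=\sum_ic_iD_if=\sum_i(\tanh\partial_iU-x_i)\,\partial_if,\qquad c_i=\tfrac12(1-x_i\tanh\partial_iU),
\]
and we write $P_t=e^{tL}$.

As in \cite{AC}, \cite{EMS}, we work under the \emph{planted} law of the couplings and the initial state,
\begin{equation}\label{planted}
\P^*(dJ,x)=2^{-n}e^{U(x)-\beta^2n/2}\,\P(dJ)=\frac{Z_n}{\E Z_n}\,\mu_n(x)\,\P(dJ).
\end{equation}
Under $\P^*$, the law of $x$ given $J$ is $\mu_n$, and given $x$ the variables $J_S-\theta x_S$ are independent standard Gaussians. Set $\CC_n^*(t)=\E^*\CC_n(t)$.

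Let $\Omega_n$ be the convex set of couplings for which the matrix $(\partial_i\partial_kU(x))_{i,k}$ has operator norm at most $K_*$ for every $x$. Under $\P$, its quadratic form at a fixed $x$ and a fixed unit vector is a centered Gaussian variable of variance $O(1/n)$. Planting changes each entry by $O(1/n)$. A union bound over $x$ and over a net of the unit sphere thus shows that $\P^*(\Omega_n^c)\le e^{-n}$ for a large enough constant $K_*$, which we fix.

The first lemma is a gradient bound of Bakry--\'Emery type \cite{BE}.

\begin{lemma}\label{L:grad}
On $\Omega_n$ we have $|\nabla P_tf|^2\le e^{Kt}P_t|\nabla f|^2$ for all $f$ and all $t\geq0$.
\end{lemma}

\begin{proof}
Let $U_{ik}=\partial_i\partial_kU$ and $B_{ik}=\partial_k\tanh\partial_iU$. On $\Omega_n$ we have $\sum_iU_{ik}^2\le K_*^2$. Since $B_{ik}=\sech^2(\partial_iU)U_{ik}+O(U_{ik}^2)$, the matrix $B$ has bounded operator norm (the error matrix has bounded row and column sums). Since $\sech^2(\partial_iU)\le4c_i$ and $\log\sech^2$ is Lipschitz, we also have $|B_{ik}|\le Kc_i|U_{ik}|$.

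The product rule $\partial_k(fg)(x)=f(x)\partial_kg(x)+g(x^k)\partial_kf(x)$ gives
\[
\partial_kLf=L\partial_kf-\partial_kf+\sum_iB_{ik}(\partial_if-2x_k\partial_i\partial_kf).
\]
Therefore
\begin{align*}
L|\nabla f|^2-2\nabla f\cdot\nabla Lf
&\geq4\sum_{i,k}\bigl(c_i(\partial_i\partial_kf)^2+B_{ik}x_k\,\partial_kf\,\partial_i\partial_kf\bigr)-2\|B\|\,|\nabla f|^2\\
&\geq-\sum_{i,k}\frac{B_{ik}^2}{c_i}(\partial_kf)^2-2\|B\|\,|\nabla f|^2\ \geq\ -K|\nabla f|^2 .
\end{align*}
Hence $u\mapsto e^{Ku}P_u|\nabla P_{t-u}f|^2$ is non-decreasing on $[0,t]$.
\end{proof}

\begin{lemma}\label{L:conc}
Fix $t\geq0$. Under $\P^*$, $R(X_n(0),X_n(t))-\CC_n^*(t)\to0$ in probability. If $\beta\le\beta_c$, then $\CC_n(t)-\CC^*_n(t)\to0$ in $\P$-probability.
\end{lemma}

\begin{proof}
Fix the initial state $x$. Let $f=R(x,\cdot)$, so that $|\nabla f|^2=1/n$, and let $\Psi(J,x)=P_tf(x)$. On $\Omega_n$, Lemma \ref{L:grad} gives
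\[
P_tf^2-(P_tf)^2=\int_0^tP_u\sum_ic_i(D_iP_{t-u}f)^2du\le K_t/n .
\]
A variation $\dot J$ of the couplings produces a variation $\dot U$ of $U$ with $|\nabla\dot U|^2\le pv|\dot J|^2$, by the Cauchy--Schwarz inequality. By Duhamel's formula, on $\Omega_n$,
\[
|\dot\Psi|\le\int_0^tP_u\bigl(|\nabla\dot U|\,|\nabla P_{t-u}f|\bigr)(x)\,du\le K_t|\dot J|/\sqrt n .
\]
So $\Psi(\cdot,x)$ agrees on $\Omega_n$ with a bounded function of $J$ whose Lipschitz constant is $K_t/\sqrt n$. By the symmetry $J_S\mapsto J_Sx_S$, the law of $\Psi$ given $x$ does not depend on $x$. Gaussian concentration now shows that, for every $\delta>0$, $\P^*(|\Psi-\CC_n^*(t)|>\delta)$ is exponentially small in $n$. This proves the first claim. If $\beta\le\beta_c$ then, by \eqref{planted}, events of exponentially small $\P^*$-probability have vanishing probability under $\mu_n(x)\P(dJ)$. The second claim follows.
\end{proof}

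\section{The cavity limit.}\label{S6}

We now show that a tagged spin behaves as if it were coupled to a Gaussian bath. This is the dynamical cavity method of theoretical physics (see \cite{SZ}, and \cite{Sz} for Glauber dynamics with $p=2$). For $p=2$ and initial states independent of the couplings, a limit theorem was obtained by large deviations in \cite{Gr}. We give a proof by Dirichlet forms, which is the formulation needed in Section \ref{S7}.

\subsection{A spin in a Gaussian bath.}\label{S6.1}
Let $M(t)=\int e^{-\omega t}\varrho(d\omega)$, where $\varrho$ is a measure on $[0,\infty)$ with total mass $v$ and finite second moment. We write $\langle\varphi\rangle=\int\varphi\,d\varrho$. Under a probability $\pi_0$, let $W$ be the isonormal Gaussian process on $L^2(\varrho)$ and let $s$ be an independent uniform sign. Set
\[
h=W(1),\qquad \pi=e^{sh-v/2}\,\pi_0,\qquad W^s(\varphi)=W(\varphi)-s\langle\varphi\rangle .
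\]
Under $\pi$, the sign $s$ is uniform and $W^s$ is an isonormal process independent of $s$.

By the \emph{free bath} we mean the stationary Ornstein--Uhlenbeck process $(W_t)$ with covariance $E\,W_0(\varphi)W_t(\varphi')=\langle\varphi\varphi'e^{-\omega t}\rangle$. Its carr\'e du champ is $[f,g]=\langle\omega\,\mathsf Df\,\mathsf Dg\rangle$, where $\mathsf D$ is the Malliavin derivative, $\mathsf DF(W(\varphi))=F'(W(\varphi))\varphi$. Let $\LL_0$ be the self-adjoint generator on $L^2(\pi)$ under which $s$ is frozen and $W^s$ evolves as the free bath. Thus, if $\omega\varphi\in L^2(\varrho)$,
\begin{equation}\label{L0}
\LL_0F(s,W(\varphi))=-W^s(\omega\varphi)\,F'+\langle\omega\varphi^2\rangle\,F'' .
\end{equation}
Let $\Pi$ be the conditional expectation given $W$, under which $s$ has mean $\tanh h$. We set
\[
\LL=\LL_0+\Pi-I,\qquad \FF[M](t)=\pi(s\,e^{t\LL}s).
\]
The Dirichlet form of $\LL$ is $\EE(f)=\pi([f,f])+\pi((f-\Pi f)^2)$.

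Let $\DD$ be the linear span of the functions $\alpha(s)e^{iW(\varphi)}$, where $\varphi$ is a real linear combination of the functions $e^{-t\omega}$, $t\geq0$. This space is dense, lies in the domain of $\LL_0$, and is invariant under $e^{t\LL_0}$. It is therefore a core for $\LL_0$, and also for its bounded perturbation $\LL$.

\begin{lemma}\label{L:unique}
If $M_1$ and $M_2$ are two such functions with the same $v$, then
\[
|\FF[M_1](t)-\FF[M_2](t)|\le Kte^{t}\int_0^t|M_1-M_2|\,du .
\]
\end{lemma}

\begin{proof}
The spin is resampled at the points $u_1<\dots<u_k$ of a rate one Poisson process on $[0,t]$. Call $s_0,\dots,s_k$ its successive values. At time $u_l$ the process $W$ does not jump, so $W^s(\varphi)$ jumps by $-(s_l-s_{l-1})\langle\varphi\rangle$. By linearity of the bath, the field at time $u_i$ is
\[
h_i=\eta(u_i)+vs_{i-1}-\sum_{1\le l<i}M(u_i-u_l)(s_l-s_{l-1}),
\]
where $\eta$ is a stationary centered Gaussian process with covariance $M$. Given the times, the probability of $(s_0,\dots,s_k)$ is $\frac12E\prod_i\frac12(1+s_i\tanh h_i)$. Interpolate linearly between $M_1$ and $M_2$, and use Gaussian integration by parts. This probability then changes by at most $K\sum_{l<i}|M_1-M_2|(u_i-u_l)$. Summing over the $2^{k+1}$ sequences and averaging over the Poisson process gives the claim.
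\end{proof}

\subsection{Convergence of the correlation function.}

\begin{proposition}\label{P:cavity}
For every $\beta>0$, $\CC_n^*$ converges locally uniformly to a completely monotone function $\CC_\beta$ with $\CC_\beta(0)=1$ and $|\CC'_\beta|\le1$. The function $M=m_\beta(\CC_\beta)$ is of the type considered in Subsection \ref{S6.1}, and $\CC_\beta=\FF[M]$.
\end{proposition}

\begin{proof}
Write configurations as $(x,s)$ with $x\in\VV_{n-1}$. By symmetry, $\CC_n^*(t)=\E^*[sP_ts]$. By the spectral theorem, $\CC_n^*$ is completely monotone and $1$-Lipschitz. We fix a subsequence along which it converges to a function $C$, set $M=m_\beta(C)$, which is completely monotone, and show that $C=\FF[M]$. Lemma \ref{L:unique} and Gronwall's inequality then imply that the limit point is unique.

\smallskip
\noindent\emph{Step 1: removing a spin.}
We have $U(x,s)=U'(x)+sh(x)$. Here $U'$ involves the couplings $J'$ that do not contain site $n$. Calling $J''$ the other couplings,
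\[
h(x)=(J'',\chi(x)),\qquad\chi(x)=\theta\,(x_S)_{|S|=p-1},\qquad|\chi(x)|^2=v .
\]
Let $L'$, $P'_t$ and $c'_k$ refer to the Glauber dynamics of $U'$, and let $[f,g]'=\frac12\sum_kc_k'D_kfD_kg$. The results of Section \ref{S5} apply to this system. Let $\P'$ be the law under which $(J',x)$ is planted for $U'$, $J''$ is standard Gaussian and $s$ is uniform, all three independently. Then $\P^*=e^{sh-v/2}\,\P'$, and $(J',x)$ has the same law under $\P^*$ and $\P'$.

On $\Omega_n$ we have $|\nabla h|\le K_*$, and $U'$ obeys the same Hessian bound as $U$. For a function $f$ of $x$ only, $|(L-L')f|\le|\nabla h|\,|\nabla f|$. By Duhamel's formula and Lemma \ref{L:grad}, the mean overlaps of the two dynamics thus differ by $O(n^{-1/2})$. By Lemma \ref{L:conc}, the overlap of the dynamics $L'$ at lag $t$ converges to $C(t)$ in $\P'$-probability.

\smallskip
\noindent\emph{Step 2: the cavity field.}
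We disregard the event on which Lemma \ref{L:grad} fails for $L'$. It depends on $J'$ only, its probability is exponentially small, and on it the variables below have conditional moments that are polynomial in $n$. Set
\[
\Phi_t=P_t'\chi,\qquad h_t=P_t'h=(J'',\Phi_t),\qquad\Xi_{t,u}=(\Phi_t,\Phi_u).
\]
Since $(\chi(x),\chi(y))=vR(x,y)^{p-1}+O(1/n)$, Step 1 and reversibility show that $\Xi_{t,u}\to M(t+u)$ in probability.

Next, $L'x_S=-2x_S\sum_{k\in S}c_k'$ and $\sum_l(D_lc'_k)^2\le K$. Hence $|L'\chi|\le K$, and the Dirichlet form of $L'\chi$, summed over its components, is at most $K$. The first bound implies that the spectral measure $\varrho$ of $M$ has a finite second moment. The second implies, by the spectral theorem, that $\E'|L'\Phi_t-r^{-1}(\Phi_{t+r}-\Phi_t)|^2\le Kr$. It follows that $(L'\Phi_t,\Phi_u)\to M'(t+u)$ and $(L'\Phi_t,L'\Phi_u)\to M''(t+u)$ in probability. Given $(J',x)$, the variables $h_t$ and $L'h_t$ are jointly Gaussian under $\P'$, with bounded variances. Therefore
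\begin{equation}\label{fdd}
(s,h_t,L'h_t)_{t\geq0}\ \text{ under }\P^*\quad\Longrightarrow\quad(s,W(e^{-t\omega}),-W(\omega e^{-t\omega}))_{t\geq0}\ \text{ under }\pi,
\end{equation}
in the sense of finite dimensional distributions, with uniformly bounded moments.

For any fixed vector $\mathsf e$, the Cauchy--Schwarz inequality gives $|\nabla(\mathsf e,\chi)|^2\le K|\mathsf e|^2/n$. By Lemma \ref{L:grad},
\begin{equation}\label{deloc}
\sum_k(\mathsf e,\partial_k\Phi_t)^2\le K_t|\mathsf e|^2/n .
\end{equation}
So, given $(J',x)$, the Gaussian vector $\nabla h_t$ has a covariance matrix of norm $O(1/n)$. This has three consequences.
\begin{itemize}
\item[(a)] In every $L^r(\P')$, $r<\infty$, $|\nabla h_t|$ is bounded and $\max_k|D_kh_t|\to0$. The latter variable has bounded exponential moments.
\item[(b)] $[h_t,h_u]'$ differs by $o(1)$ in $L^2(\P')$ from its average over $J''$, which is
\[
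\tfrac12\bigl(L'\Xi_{t,u}-(L'\Phi_t,\Phi_u)-(\Phi_t,L'\Phi_u)\bigr)=\tfrac12L'\Xi_{t,u}-M'(t+u)+o(1).
\]
\item[(c)] $|\nabla\Xi_{t,u}|^2=O(1/n)$. This follows from \eqref{deloc} and the identity
\[
D_k\Xi_{t,u}=(D_k\Phi_t,\Phi_u)+(\Phi_t,D_k\Phi_u)+(D_k\Phi_t,D_k\Phi_u).
\]
\end{itemize}

\smallskip
\noindent\emph{Step 3: the generator.}
Fix $z>0$ and let $\phi=z(z-L)^{-1}s$. Let $\EE_n(f,g)=-\E^*[fLg]$. Then $|\phi|\le1$ and $\EE_n(\phi,\phi)\le z$. For a family $\xi=(\xi_k)_{k<n}$ of functions set
\[
\BB(\xi)=\tfrac12\,\E'\sum_kc_k'\,\xi_k\,D_k\phi .
\]
We have $|\log(c_k/c'_k)|\le|D_kh|$. By the Cauchy--Schwarz inequality,
\[
|\BB(\xi)|^2\le z\,\E'\Bigl[e^{v/2+|h|+\max_k|D_kh|}\sum_k|\xi_k|^2\Bigr].
\]
Hence $\BB(\xi)\to0$ whenever $\sum_k|\xi_k|^2\to0$ in $L^2(\P')$. Together with (a), this justifies the first order Taylor expansions below.

Let $\varphi=\sum_jr_je^{-t_j\omega}$, $y=\sum_jr_jh_{t_j}$, $f=\alpha(s)e^{iy}$ and $\Upsilon=e^{sh-v/2}f$. The contribution of the sites $k<n$ to $\EE_n(f,\phi)$ is $i\BB(\Upsilon Dy)+o(1)$. For $Y=y$ or $Y=\Xi_{t,u}$, use the summation by parts formula $\E'[Y,\Upsilon\phi]'=-\E'(\Upsilon\phi L'Y)$ and the product rule $D_k(\Upsilon\phi)=\Upsilon(x^k)D_k\phi+\phi D_k\Upsilon$. They give
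\begin{equation}\label{ibp}
\BB(\Upsilon DY)=-\E'\bigl(\phi\,\Upsilon\,(L'Y+[Y,sh+iy]')\bigr)+o(1).
\end{equation}
For $Y=\Xi_{t,u}$, (c) and \eqref{ibp} show that $\E'(\phi\Upsilon L'\Xi_{t,u})\to0$. By (b), we may thus replace $[y,h]'$ by $\langle\omega\varphi\rangle$ and $[y,y]'$ by $\langle\omega\varphi^2\rangle$ when we apply \eqref{ibp} to $Y=y$. Adding the contribution of site $n$, we arrive at
\[
\EE_n(f,\phi)=-\E^*\Bigl[\phi\,\Bigl(f\cdot\bigl(iL'y+is\langle\omega\varphi\rangle-\langle\omega\varphi^2\rangle\bigr)+\Pi f-f\Bigr)\Bigr]+o(1),
\]
where $\Pi$ again averages over $s$ with mean $\tanh h$. Under the correspondence \eqref{fdd}, the function that multiplies $\phi$ is $\LL$ applied to $\alpha(s)e^{iW(\varphi)}$.

\smallskip
\noindent\emph{Step 4: conclusion.}
Given $\delta>0$, choose $g\in\DD$ with $\|g-z^{-1}\LL g-s\|_{L^2(\pi)}\le\delta$, and let $f$ be the corresponding function of the $n$-spin system. By Step 3 and \eqref{fdd},
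\[
\E^*[sf]=\E^*[\phi f]+z^{-1}\EE_n(f,\phi)
\]
is within $\delta+o(1)$ of $\E^*[\phi s]=\wh{\CC^*_n}(z)$. On the other hand $\E^*[sf]\to\pi(sg)$, which is within $\delta$ of $\pi(s\,z(z-\LL)^{-1}s)$. Hence $\wh C=\wh{\FF[M]}$.
\end{proof}

\section{Expansion of the spin correlation.}\label{S7}

If the bath were made of a frozen part of variance $m$ and of a very fast part, the spin correlation would settle at $\psi(m)$. The next proposition computes the correction due to the modes of the bath that relax on the time-scale of observation. Write $\tg=\tanh$ and
\[
B(m)=\tfrac12E\bigl[\tg''(m+\sqrt mZ)^2\bigr].
\]

\begin{proposition}\label{P:exp}
Consider functions $M$ as in Subsection \ref{S6.1}, with $v$ and $\langle\omega\rangle$ bounded by a fixed constant, and let $C=\FF[M]$.

\noindent{\rm(i)} For all $z>0$,
\begin{equation}\label{crude}
0\le\wh C(z)-\psi(\wh M(z))\le K\bigl(\Var_z(M)+z\bigr).
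\end{equation}
{\rm(ii)} Let $M_j$, $z_j$ and $\sigma_j\to0$ satisfy $z_j=o(\sigma_j^2)$, $\Var_{z_j}(M_j)=O(\sigma_j^2)$, and
\begin{equation}\label{gap}
\limsup_{\omega_0\downarrow0}\ \limsup_j\ \bigl(\wh M_j(\omega_0)-\wh M_j(z_j)\bigr)\le0 .
\end{equation}
Then
\begin{equation}\label{sharp}
\wh C_j(z_j)=\psi(\wh M_j(z_j))+B(\wh M_j(z_j))\Var_{z_j}(M_j)+o(\sigma_j^2).
\end{equation}
\end{proposition}

Note that the fast modes of the bath have a variance of order one, so they cannot be treated as a small perturbation. Lemma \ref{L:rank} below deals with this difficulty.

\subsection{Preparations.}
Fix $z$. We use the dual norms familiar from \cite{KV},
\[
\|f\|_+^2=\pi(f^2)+z^{-1}\EE(f),\qquad\|r\|_-^2=\pi\bigl(r\,z(z-\LL)^{-1}r\bigr)=\sup_g\frac{\pi(rg)^2}{\|g\|_+^2}\le\pi(r^2).
\]
Then $\wh C(z)=\|s\|_-^2$. Completing the square gives, for every $f$ in the domain of $\LL$,
\begin{equation}\label{var}
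\wh C(z)=\II(f)+\|s-f+z^{-1}\LL f\|_-^2,\qquad \II(f):=2\pi(sf)-\|f\|_+^2 .
\end{equation}

We split the field into a slow and a fast part. Let $\ell(\omega)=z/(z+\omega)$, so that $\omega\ell=z(1-\ell)$, and set
\begin{gather*}
m=\langle\ell\rangle=\wh M(z),\qquad v_1=v-m,\qquad\nu=\langle\ell(1-\ell)\rangle,\\
\xi=W(\ell),\qquad\zeta=W(1-\ell),\qquad w=W^s(1-\ell)=\zeta-sv_1 .
\end{gather*}
Under $\pi_0$, the variables $\xi$ and $\zeta$ have variances $m-\nu$ and $v_1-\nu$, and covariance $\nu$. Writing $\bar\ell=\ell(\bar\omega)$, define
\[
k(\omega,\bar\omega)=\frac z{z+\omega+\bar\omega}-\ell\bar\ell=\frac{z\,(1-\ell)(1-\bar\ell)}{z+\omega+\bar\omega}\in[0,1],
\qquad \varsigma(t)=\langle(1-\ell)^2e^{-\omega t}\rangle .
\]
Let $T$ be an independent exponential time of rate $z$. Since $k=(k+\ell\bar\ell)(1-\ell)(1-\bar\ell)$,
\begin{equation}\label{V}
V:=\Var_z(M)=\iint k\,d\varrho\,d\varrho=V_2+\nu^2,
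\end{equation}
where
\[
V_2:=\iint k\,(1-\ell)(1-\bar\ell)\,d\varrho\,d\varrho=E\varsigma(T)^2 .
\]

\begin{lemma}\label{L:rank}
Let $r=P(s,\xi,w)$, where $P$ is a polynomial in $w$ of degree at most two, whose coefficients are smooth in $\xi$ and bounded together with each of their derivatives. Let $d\in\{2,3\}$, and suppose that for all $x\in\R$ and all $0\le j<d$,
\begin{equation}\label{rank}
\sum_{s=\pm1}e^{sx}\,E\bigl[(s+\partial_w)^jP(s,x,\sqrt{v_1}Z)\bigr]=0 .
\end{equation}
Then $\|r\|_-^2\le K\bigl(\nu^d+E\varsigma(T)^d+z\bigr)$.
\end{lemma}

\begin{proof}
Set $\rho(\xi,\zeta)=\frac12\sum_se^{s(\xi+\zeta)-v/2}P(s,\xi,\zeta-sv_1)$. For a smooth function $g$,
\[
\pi(rg)=\pi_0(\rho\,\Pi g)+\pi\bigl((r-\Pi r)(g-\Pi g)\bigr),
\]
and the last term is at most $K\sqrt z\,\|g\|_+$ in absolute value. Write $g=g_e+sg_o$, where $g_e$ and $g_o$ are functions of $W$. Then $\Pi g=g_e+g_o\tanh h$, so that $\mathsf D\Pi g=\Pi\mathsf Dg+g_o\sech^2h$. Also $\pi((g-\Pi g)^2)=\pi(g_o^2\sech^2h)$. Hence
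\[
\pi([\Pi g,\Pi g])\le2\pi([g,g])+2\langle\omega\rangle\,\pi((g-\Pi g)^2)\le K\EE(g).
\]
The law of $W$ under $\pi$ has density $e^{-v/2}\cosh h\geq e^{-v/2}$ with respect to its law under $\pi_0$. So the $+$ norm of $\Pi g$, computed for the free bath, is at most $K\|g\|_+$. By duality for the free bath,
\begin{equation}\label{free}
\|r\|_-^2\le K\,E\bigl[\rho(\xi_0,\zeta_0)\rho(\xi_T,\zeta_T)\bigr]+Kz,
\end{equation}
where $\xi_t=W_t(\ell)$ and $\zeta_t=W_t(1-\ell)$.

Fix $t$, and let $\Sigma_1$ be the covariance matrix of $(\xi_0,\zeta_0,\xi_t,\zeta_t)$. Let $\Sigma_0$ be the covariance matrix obtained by keeping the law of $(\xi_0,\xi_t)$ and replacing $\zeta_0$ and $\zeta_t$ by two variables of variance $v_1$, independent of each other and of $(\xi_0,\xi_t)$. The entries of $\Sigma_1-\Sigma_0$ are at most $\nu+\varsigma(t)$ in absolute value. Let $I(u)$ be the expectation of $\rho\otimes\rho$ under the covariance $(1-u)\Sigma_0+u\Sigma_1$. By Gaussian integration by parts, $I^{(j)}(u)$ is a sum of expectations of derivatives of order $2j$ of $\rho\otimes\rho$, each multiplied by $j$ entries of $\Sigma_1-\Sigma_0$. If $j<d$, then in each term one of the two factors $\rho$ is differentiated fewer than $d$ times in $\zeta$. At $u=0$, the average of this factor over its variable $\zeta$ vanishes, by \eqref{rank} and a shift of the Gaussian variable. Thus $I^{(j)}(0)=0$ for $j<d$, and Taylor's formula gives $|I(1)|\le K(\nu+\varsigma(t))^d$. Inserting this in \eqref{free} proves the lemma.
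\end{proof}

\subsection{Proof of Proposition \ref{P:exp}.}
Let $y=m+\sqrt mZ$. The densities of $y$ at $x$ and at $-x$ have ratio $e^{2x}$, so that
\begin{equation}\label{nishi}
E\varphi(y)=E[\tg(y)\varphi(y)]\qquad\text{for every bounded odd }\varphi .
\end{equation}
In particular $\psi(m)=E\,\tg(y)^2$. For a smooth odd function $F$ we have, by symmetry in $s$,
\begin{equation}\label{IF}
\II(F(\xi))=E\bigl[(2F-F^2-\nu F'^2)(m+\sqrt{m-\nu}\,Z)\bigr].
\end{equation}

\smallskip
\noindent\emph{Step 1: the lower bound.}
Take $F(x)=E\,\tg(x+\sqrt\nu Z)$. Keeping the first two terms of the Hermite expansion, $F^2+\nu F'^2\le E\,\tg(\cdot+\sqrt\nu Z)^2$. By \eqref{var} and \eqref{IF}, $\wh C(z)\geq E[2\tg(y)-\tg(y)^2]=\psi(m)$.

\smallskip
\noindent\emph{Step 2: a test function and its residual.}
Now take $f=\tg(\xi)$, and expand \eqref{IF} in $\nu$ by means of the heat equation. With all functions evaluated at $y$, the coefficient of $\nu$ is $E[(\tg-1)\tg'']$, which vanishes by \eqref{nishi}. The coefficient of $\nu^2$ is
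\[
E\bigl[\tfrac18(2\tg-\tg^2)''''+\tfrac12(\tg'^2)''\bigr]=\tfrac14E[(1-\tg)\tg'''']+\tfrac14E[\tg''^2]=\tfrac12B(m).
\]
Hence
\begin{equation}\label{If}
\II(f)=\psi(m)+\tfrac12B(m)\,\nu^2+O(\nu^3).
\end{equation}
By \eqref{L0}, the residual in \eqref{var} is $s-\tg-\tg'w+\nu\tg''$, with $\tg$ and its derivatives evaluated at $\xi$. We write it as $r_0+r_1$, where
\[
r_0=\tfrac12\tg''\cdot(w^2-v_1)+\nu\tg'',\qquad r_1=s-\tg-\tg'w-\tfrac12\tg''\cdot(w^2-v_1).
\]
For $r_1$, the left-hand side of \eqref{rank} with $j=0,1,2$ is twice
\[
\sinh-\tg\cosh,\qquad\cosh-\tg\sinh-\tg'\cosh,\qquad\sinh-\tg\cosh-2\tg'\sinh-\tg''\cosh .
\]
All three functions vanish identically, so Lemma \ref{L:rank} applies with $d=3$. It applies with $d=2$ to the first term of $r_0$, and the second term of $r_0$ is $O(\nu)$ in $L^2(\pi)$. Therefore
\begin{equation}\label{r01}
\|r_0\|_-^2\le K(V+z),\qquad\|r_1\|_-^2\le K\bigl(\nu^3+E\varsigma(T)^3+z\bigr).
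\end{equation}
Since $\nu,\varsigma\le v$, the upper bound in \eqref{crude} follows from \eqref{var}, \eqref{V}, \eqref{If} and \eqref{r01}.

\smallskip
\noindent\emph{Step 3: negligible terms.}
From now on we are in the situation of (ii), and we drop the index $j$. Let $\eta=\langle(1-\ell)1_{\omega\le\omega_0}\rangle$. For $z\le\omega_0/2$,
\[
\wh M(\omega_0)-\wh M(z)=\Bigl\langle(1-\ell)\,\frac{\omega_0-z}{\omega_0+\omega}\Bigr\rangle\geq\frac\eta4 .
\]
By \eqref{gap}, $\eta\to0$ as $j\to\infty$ and then $\omega_0\to0$. Now $\nu\le\eta+vz/\omega_0$. Also $\varsigma(t)\le\eta+ve^{-\omega_0t}$, so that $E\varsigma(T)^3\le\eta V+v^3z/\omega_0$. Consequently
\begin{equation}\label{small1}
\nu\to0\qquad\text{and}\qquad\|r_1\|_-=o(\sigma).
\end{equation}
Next let $k_1(\omega)=\int k(\omega,\bar\omega)\varrho(d\bar\omega)$. Splitting this integral at $\bar\omega=\omega_0$ gives
\[
(1+\omega/z)\,k_1(\omega)\le\min\bigl(v,\ \eta+v(z+\omega)/\omega_0\bigr).
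\]
Splitting a second time, at $\omega=\omega_0^2$, and using $\langle k_1\rangle=V$, we get
\[
\langle(1+\omega/z)k_1^2\rangle\le(\eta+vz/\omega_0+v\omega_0)V+v^3z/\omega_0^2 .
\]
Hence
\begin{equation}\label{small2}
\langle(1+\omega/z)k_1^2\rangle=o(\sigma^2).
\end{equation}

\smallskip
\noindent\emph{Step 4: the main term.}
It remains to compute $\|r_0\|_-$. Let $\alpha=\frac12\tg''(\xi)$ and $\bar w=w^2-(v_1-\nu)$, so that $\bar w$ is centered and $r_0=\alpha(\bar w+\nu)$. Let $Q$ and $Q^s$ be the elements of the second Wiener chaos of $W$ and of $W^s$ with kernel $k$. Then
\[
(1-z^{-1}\LL_0)Q^s=\bar w,\qquad\pi((Q^s)^2)\le2V,\qquad Q=Q^s+2sW^s(k_1)+V .
\]
Set $g=\alpha(Q+\nu)$ and $g_0=\alpha(Q^s+\nu)$. Let $(f,f')_0=\pi(ff'+z^{-1}[f,f'])$, with associated norm $\|\cdot\|_0\le\|\cdot\|_+$. Since $z^{-1}[\alpha,\alpha]\le K\nu$, \eqref{small2} gives $\|g-g_0\|_0=o(\sigma)$. For every smooth $f$, the product rule and integration by parts yield
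\[
(g_0,f)_0=\pi(r_0f)+z^{-1}\pi\bigl((Q^s+\nu)[\alpha,f]\bigr)-z^{-1}\pi\bigl(f\,[Q^s,\alpha]\bigr).
\]
The second term is at most $K\sqrt{\nu V}\,\|f\|_0$ in absolute value. In the third, $z^{-1}[Q^s,\alpha]=\tg'''(\xi)W^s(k_2)$, where $k_2(\omega)=\int k\,(1-\bar\ell)\varrho(d\bar\omega)$ lies between $0$ and $k_1(\omega)$. By \eqref{small1} and \eqref{small2},
\begin{equation}\label{riesz}
(g_0,f)_0=\pi(r_0f)+o(\sigma)\|f\|_0,\qquad\text{uniformly in }f.
\end{equation}
As $g$ does not depend on $s$, its scalar product with any $f$ is the same for $\|\cdot\|_+$ as for $\|\cdot\|_0$. So \eqref{riesz} shows that $g$ represents the functional $f\mapsto\pi(r_0f)$ for $\|\cdot\|_+$, up to an error of norm $o(\sigma)$. Using \eqref{riesz} once more, with $f=g_0$, we find
\begin{equation}\label{r0}
\|r_0\|_-=\|g_0\|_0+o(\sigma),\qquad\|g_0\|_0^2=\pi(r_0g_0)+o(\sigma)\|g_0\|_0 .
\end{equation}

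To evaluate $\pi(r_0g_0)=\pi(\alpha^2(\bar w+\nu)(Q^s+\nu))$, expand $(\bar w+\nu)(Q^s+\nu)$ into Wiener chaoses of $W^s$. The constant term is $2V_2+\nu^2$. By Gaussian integration by parts, the components of orders two and four contribute bounded multiples of the scalar products of their kernels with $\ell^{\otimes2}$ and $\ell^{\otimes4}$. These are
\[
4\nu\iint k\,(1-\ell)\bar\ell\,d\varrho\,d\varrho+\nu\iint k\,\ell\bar\ell\,d\varrho\,d\varrho+\nu^3\qquad\text{and}\qquad\nu^2\iint k\,\ell\bar\ell\,d\varrho\,d\varrho ,
\]
and both are $O(\nu V)$. Since $\pi(\alpha^2)=\frac12B(m)+O(\nu)$, \eqref{small1} and \eqref{r0} give
\[
\|r_0+r_1\|_-^2=\tfrac12B(m)\,(2V_2+\nu^2)+o(\sigma^2).
\]
Adding \eqref{If} and using $V=V_2+\nu^2$, we obtain \eqref{sharp}. \qed

\section{Proofs of the results of Subsection \ref{S1.2}.}\label{S8}

\begin{proof}[Proof of Theorems \ref{T:crit}, \ref{T:times} and \ref{T:twostep}]
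Fix $0<\beta_0<\beta_d$. We verify the conditions of Theorem \ref{T:abstract} for the functions $C_\beta=\CC_\beta$ of Proposition \ref{P:cavity}. Let $m'$ and $m''$ be the first two derivatives of $m_{\beta_d}$ at $q_d$. In Appendix \ref{A} we prove Condition (A0), with $K_0=w_3/w_2^2$, together with the identity
\begin{equation}\label{id}
\lambda K_0=B(m_d)\,m'^2+\tfrac12\psi'(m_d)\,m'' .
\end{equation}

Write $M=m_\beta(\CC_\beta)$ and $c=\wh\CC_\beta(z)$. Since $p\geq3$, we have for $0\le x\le1$
\[
v\,c^{p-3}(x-c)^2\le m_\beta(x)-m_\beta(c)-m_\beta'(c)(x-c)\le K(x-c)^2 .
\]
Taking $x=\CC_\beta(T)$ and averaging over $T$, we get
\[
v\,c^{p-3}\Var_z(\CC_\beta)\le\wh M(z)-m_\beta(c)\le K\Var_z(\CC_\beta).
\]
Also $\Var_z(M)\le K\Var_z(\CC_\beta)$. Now
\begin{equation}\label{split}
\Delta_\beta(c)=\bigl(c-\psi(\wh M(z))\bigr)+\bigl(\psi(\wh M(z))-\psi(m_\beta(c))\bigr),
\end{equation}
and $\psi'$ is bounded above and below by positive constants on $[0,v]$. Condition (A1) thus follows from \eqref{crude}.

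Assume next \eqref{A2h}, and write $\Sigma_j=\Var_{z_j}(\CC_{\beta_j})$. Expanding the polynomial $m_{\beta_j}$ around $q_d$ gives
\[
\wh M_j(z_j)=m_{\beta_j}(\wh\CC_{\beta_j}(z_j))+\tfrac12m''\Sigma_j+o(\sigma_j^2),\qquad\Var_{z_j}(M_j)=m'^2\Sigma_j+o(\sigma_j^2).
\]
In particular $\wh M_j(z_j)\to m_d$. Lemma \ref{L:away} uses only (A0) and (A1). By its part (ii) and a diagonal argument, $\limsup_{\omega_0\downarrow0}\limsup_j\wh M_j(\omega_0)\le m_d$. So \eqref{gap} holds. Inserting \eqref{sharp} in \eqref{split} and using \eqref{id}, we obtain \eqref{A2}. Condition (A2) is verified, and Theorem \ref{T:abstract} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:limit}]
The convergence follows from Lemma \ref{L:conc} and Proposition \ref{P:cavity}. For $\beta\le\beta_d$, the value of $\CC_\beta(\infty)$ is given by Theorem \ref{T:abstract}. Let $\beta>\beta_d$. Both terms in \eqref{split} are non-negative, whereas $\Delta_\beta(q_d)<0$. So the continuous function $\wh\CC_\beta$, which tends to $1$ as $z\to\infty$, stays above $q_d$. Hence $\CC_\beta(\infty)\geq q_d$.
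\end{proof}

\appendix
\section{Calculations.}\label{A}

In this appendix we prove Lemma \ref{L:fixed}, Condition (A0) and \eqref{id}. With $y=m+\sqrt mZ$, we have $\frac d{dm}E\varphi(y)=E[\varphi'+\frac12\varphi''](y)$. Combined with \eqref{nishi}, this gives
\begin{equation}\label{psi'}
\psi'(m)=E\sech^4y=e^{-m/2}E\sech^3(\sqrt mZ),\qquad\psi''(m)=E[\tg'\tg'''](y).
\end{equation}
The function $\sech^3$ is a characteristic function. Hence $E\sech^3(\sqrt mZ)$ is a mixture of decreasing exponentials of $m$. It follows that $\psi'$ is log-convex and that $\psi''\le-\psi'/2$.

The function $F(m)=\psi(m)^{p-1}/m$ vanishes at $0$ and at $\infty$. Its critical points are the solutions of $e(m)=1/(p-1)$, where $e(m)=m\psi'(m)/\psi(m)$. We claim that $e'<0$ at each of them. Since
\[
me'/e=1+m\psi''/\psi'-e\le1-m/2-e,
\]
it suffices to show that $m/2+1/(p-1)>1$ at every critical point. Let $x=-\log\psi'(m)$. By log-convexity, $\psi'(u)\le\exp(-xu/m)$ for $u\le m$, so that
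\[
e(m)\geq\frac{x}{\exp(x)-1}.
\]
The right-hand side is decreasing in $x$. Since $\sech u\geq\exp(-u^2/2)$, \eqref{psi'} gives $x\le\frac m2+\frac12\log(1+3m)$. Therefore
\[
m\le1\Rightarrow x\le\tfrac65\Rightarrow e>\tfrac12,\qquad
m\le\tfrac43\Rightarrow x\le\tfrac32\Rightarrow e>\tfrac13,\qquad
m\le2\Rightarrow x\le2\Rightarrow e>\tfrac14 .
\]
These three implications prove the claim for $p=3$, $p=4$ and $p\geq5$ respectively.

Thus $F$ has a unique critical point $m_d$, and it is a non-degenerate maximum. For $q=\psi(m)$ we have $\Delta_\beta(q)=\psi(m)-\psi(p\beta^2F(m)\,m)$, and $\Delta_\beta(1)>0$. It follows that $p\beta_d^2F(m_d)=1$, and that for $\beta\le\beta_d$ and $q>0$ the function $\Delta_\beta(q)$ is positive except at $\beta=\beta_d$, $q=q_d:=\psi(m_d)$. Moreover $m_{\beta_d}(q_d)=m_d$, $\Delta_{\beta_d}'(q_d)=0$ and $\Delta''_{\beta_d}(q_d)>0$.

By \eqref{psi'} and $\tg''=-2\tg\tg'$,
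\[
\psi'(m_d)=w_2,\qquad\psi''(m_d)=4w_2-6w_3,\qquad B(m_d)=2(w_2-w_3).
\]
The equation $\Delta'_{\beta_d}(q_d)=0$ reads $m'=1/w_2$, and $m''=(p-2)m'/q_d$. With $K_0=w_3m'^2$, the definition \eqref{lambda} of $\lambda$ is exactly \eqref{id}. Furthermore,
\[
\tfrac12\Delta''_{\beta_d}(q_d)=-\tfrac12\psi''(m_d)m'^2-\tfrac12\psi'(m_d)m''=K_0(1-\lambda).
\]
This shows that $\lambda<1$, while $\lambda>0$ is clear from \eqref{lambda}. Finally, as $m_d=q_dm'/(p-1)$,
\[
-\partial_\beta\Delta_\beta(q_d)\big|_{\beta=\beta_d}=\frac{2m_dw_2}{\beta_d}=\frac{2q_d}{(p-1)\beta_d}=K_0\kappa .
\]
Taylor's formula now gives \eqref{A0}. \qed

\end{document}
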